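\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,enumerate}
\usepackage[british]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\E}{\mathcal{E}}
\newcommand{\cyl}[1]{\llbracket #1 \rrbracket}
\newcommand{\uh}{{\restriction}}

\begin{document}

\title{Almost every Turing degree is a minimal cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost every Turing degree is a minimal cover, answering a question of Barmpalias, Day and Lewis-Pye. In fact, there is a single measure-preserving Turing functional $\Gamma$ such that every 2-random set $X$ is a minimal cover of $\Gamma(X)$. It follows that, for $n \geq 2$, every $n$-random degree is a minimal cover of an $n$-random degree. This fails for $n=1$.
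\end{abstract}

\maketitle

\section{Introduction}

A recurring theme in computability theory is the question of what a typical Turing degree looks like. By Kolmogorov's 0-1-law, a measurable property of degrees holds either almost everywhere or almost nowhere, and one would like to know which is the case for the basic properties of the ordering. One of the simplest of these is being a minimal cover. A degree $\mathbf{x}$ is a \emph{minimal cover of} $\mathbf{y}$ if $\mathbf{y} < \mathbf{x}$ and no degree lies strictly between the two, and it is a \emph{minimal cover} if there is such a $\mathbf{y}$.

Spector's construction \cite{spector} shows that every degree has a minimal cover. It is harder to tell which degrees are minimal covers. Jockusch and Soare \cite{jockusch-soare} showed that no $\mathbf{0}^{(n)}$ is one, while Jockusch and Shore \cite{jockusch-shore} showed that every degree above $\mathbf{0}^{(\omega)}$ is. This cone is both null and meagre, so it tells us nothing about typical degrees. For category the matter was settled by Kumabe \cite{kumabe}: if $n \geq 2$, every $n$-generic degree is a minimal cover of an $n$-generic degree.

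For measure, the known results point the other way. Paris \cite{paris} showed that almost no degree bounds a minimal degree, and a random degree is never a strong minimal cover, since it is the join of two smaller degrees. In their study of the typical degree, Barmpalias, Day and Lewis-Pye \cite{bdl} asked for the measure of the minimal covers; see also the survey \cite{lewis-pye}. As far as we know, this problem has remained open. We show that the measure is 1, and that Kumabe's theorem holds with `random' in place of `generic'.

Part of our argument resembles the way in which Kuyper \cite{kuyper} analyses non-uniform reductions from random sets. There, the oracles are covered by countably many simply described pieces on which the reduction is uniform, and the output on a piece of positive measure is found by letting the oracles vote. (Voting arguments as such go back to de Leeuw, Moore, Shannon and Shapiro \cite{lmss} and to Sacks \cite{sacks}.) We hold our votes inside the fibres of a functional $\Gamma$. Given a set $W \leq_T X$, we find a piece of the fibre over $Y = \Gamma(X)$ on which either $Y$ computes $W$ by a vote, or $Y \oplus W$ computes $X$ by following a splitting tree.

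The obstacle is that the measure on the fibre cannot be computable from $Y$, for then a typical $X$ would split into two halves over $Y$. So, the vote has to be held with respect to a measure that is still changing. We make it change so slowly that a winner can only be overturned after two incompatible answers have both had substantial support. At such a moment we can gamble for a splitting.

In section \ref{sec-fair} we explain how a construction which changes a measure by fair bets gives rise to a functional on the random sets. In section \ref{sec-construction} we give the construction. It combines these bets with the partial splitting trees of Sacks \cite{sacks}, a tree of strategies, and Paris's device of acting only when a fixed amount of measure has converged. Next, in section \ref{sec-votes} we show that the votes are rarely wrong. Finally, in section \ref{sec-covers} we prove the main result, Theorem \ref{thm-main}.

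Let us fix some notation. Strings are binary, $\sigma \subseteq \tau$ means that $\tau$ extends $\sigma$, and $\lambda$ is Lebesgue measure on $2^\omega$. If $A$ is a string or a set of strings, then $\cyl{A}$ is the open class it generates, and we write $\mu(A)$ for $\mu(\cyl{A})$. We let $\Phi_0,\Phi_1,\dots$ list the $\{0,1\}$-valued Turing functionals, each one infinitely often. A set is \emph{$n$-random} if it avoids $\bigcap_k \E_k$ for every uniformly $\Sigma^0_n$ sequence of classes with $\lambda(\E_k) \leq 2^{-k}$. Such a set lies in only finitely many of the $\E_k$, and a 2-random set lies in no null $\Pi^0_2$-class. These facts and further background can be found in Downey and Hirschfeldt \cite{dh}.

\section{Fair systems of measures}\label{sec-fair}

We will not build $\Gamma$ directly. Instead, we regard $Y$ as a sequence of coin tosses, use these to build a measure, and draw a second set $Z$ from that measure. In this section we show that $Y \oplus Z$ has random degree, provided that the measure is built fairly.

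\begin{defi}
A \emph{fair system} is a family $(\mu_\pi)_{\pi \in 2^{<\omega}}$ of probability measures on $2^\omega$ such that $\mu_\pi(\sigma)$ is a rational number computable from $\pi$ and $\sigma$, and
\[\mu_\pi = \tfrac12(\mu_{\pi 0} + \mu_{\pi 1}).\]
Its \emph{joint measure} is the measure $\nu$ on $2^\omega \times 2^\omega$ with $\nu(\cyl{\pi} \times \cyl{\sigma}) = 2^{-|\pi|}\mu_\pi(\sigma)$.
\end{defi}

When $Y$ is clear from the context we write $\mu_s$ for $\mu_{Y \uh s}$. A string $\sigma$ is \emph{alive} at stage $s$ if $\mu_s(\sigma) > 0$, and \emph{dead} otherwise. By fairness, dead strings stay dead. We say that $Z \in 2^\omega$ \emph{survives} if all its initial segments are alive at all stages.

\begin{prop}\label{prop-limit}
For almost every $Y$, the limits $\mu^Y(\sigma) = \lim_s \mu_s(\sigma)$ exist and define a probability measure. For every Borel class $\E$ we have
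\[\nu(\E) = \int \mu^Y(\{Z \mid (Y,Z) \in \E\}) \, d\lambda(Y).\]
\end{prop}
\begin{proof}
For each $\sigma$, the sequence $\mu_s(\sigma)$ is a bounded martingale, so it converges almost everywhere. The limits are additive and therefore define a measure. By bounded convergence the equation holds for $\E = \cyl{\pi} \times \cyl{\sigma}$, and both sides are measures in $\E$.
\end{proof}

The next proposition is an instance of the transformation of computable measures due to Zvonkin and Levin \cite{zl} and Kautz \cite{kautz}.

\begin{prop}\label{prop-transfer}
For every fair system there are Turing functionals $\Gamma$ and $\Delta$, total on the non-computable sets, such that $X \mapsto (\Gamma(X),\Delta(X))$ sends $\lambda$ to $\nu$. If $X$ is $n$-random with $n \geq 2$, then $Y = \Gamma(X)$ and $Z = \Delta(X)$ satisfy the following.
\begin{enumerate}[\rm (i)]
\item $X \equiv_T Y \oplus Z$, and $Z$ survives.
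\item $Y$ is $n$-random.
\item $(Y,Z)$ lies in no $\nu$-null $\Pi^0_2$-class, and in only finitely many members of any uniformly $\Sigma^0_2$ sequence with $\nu(\E_k) \leq 2^{-k}$.
\end{enumerate}
\end{prop}
\begin{proof}
For $|\pi| = |\sigma|$ define a closed rational interval $I_{\pi,\sigma}$ of length $\nu(\cyl{\pi} \times \cyl{\sigma})$, by starting with $[0,1]$ and dividing $I_{\pi,\sigma}$ into the four intervals $I_{\pi i,\sigma j}$ in a fixed order. If $X$ is not computable then $0.X$ is irrational, so at each level it lies in exactly one interval, which has positive length and can be found from $X$. Let $Y$ and $Z$ be such that these intervals are the $I_{Y \uh s, Z \uh s}$. Then $(Y,Z)$ has distribution $\nu$, and $Z$ survives. The interval at level $s$ has length at most $2^{-s}$, so $Y \oplus Z$ computes $X$.

Within the domain of a Turing functional, the preimage of a $\Sigma^0_n$- or $\Pi^0_n$-class is again such a class, uniformly (see \cite[Lemma 2.4]{kuyper}). Our domain has measure 1, so tests for $\nu$ pull back to tests for $\lambda$. This gives (iii). It also gives (ii), because the first marginal of $\nu$ is $\lambda$.
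\end{proof}

\section{Guards, splitters and voters}\label{sec-construction}

In this section we construct our fair system. We let $\mu_0 = \lambda$. At stage $s$ we use $Y \uh s$ to place finitely many bets, and then $Y(s)$ determines $\mu_{s+1}$.

Let $\Psi_e(\tau)$ be the finite initial segment of output that $\Phi_e$ produces in $|\tau|$ steps with oracle $(Y \uh |\tau|) \oplus \tau$. This is monotone in $\tau$, and if $\Phi_e(Y \oplus Z)$ is total then it equals $\bigcup_m \Psi_e(Z \uh m)$.

\begin{defi}
A \emph{front above $\sigma$} at stage $s$ is a prefix-free set $F$ of live extensions of $\sigma$, all of length at most $s$, such that $\mu_s(F) = \mu_s(\sigma) > 0$. We say that $F'$ \emph{refines} $F$ if every member of $F'$ extends a member of $F$. We write $F[\tau]$ for the set of members of $F$ extending $\tau$.
\end{defi}

The work is done by three kinds of procedures. Informally, a \emph{guard} keeps some information about $Z$ hidden from $Y$, a \emph{splitter} builds a splitting tree for $\Psi_e$, and a \emph{voter} tries to extend one leaf of such a tree. A voter which never succeeds will compute $\Phi_e(Y \oplus Z)$ for most of the relevant $Z$.

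Each procedure has a \emph{root} $\sigma \in 2^{<\omega}$ and an \emph{index} $e \in \omega$; a procedure \emph{at} $\sigma$ is one with root $\sigma$. It may create other procedures, its \emph{children}. At some stages it is \emph{called} with a front $F$ above its root. To \emph{pass} $F$ to some children means to call each of them with $F[\tau]$, where $\tau$ is the root of that child. When a procedure is \emph{discarded}, so are all its descendants. At the beginning of each stage we delete the dead strings from all stored sets, and discard all procedures with a dead root.

At stage $0$ we create a guard with empty root and index $0$, the \emph{initial guard}. At each stage $s > 0$ we call it with the set of live strings of length $s$. A procedure with root $\sigma$ and index $e$ behaves as follows.

\bigskip
\noindent\emph{Guards.}
A guard does nothing as long as it is called with $\{\sigma\}$. The first time it is called with a front $F \neq \{\sigma\}$, it creates a splitter with index $e$ at every member of $F$. At this call and all later ones, it passes its current front to these splitters.

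\bigskip
\noindent\emph{Splitters.}
A splitter stores a front $G$, initially $\{\sigma\}$. It has one \emph{main child}, a guard at $\sigma$ with index $e+1$. For each $\tau \in G$ it has a \emph{side child}, a voter at $\tau$ with index $e$. The main child and the first side child are created together with the splitter.

Suppose the splitter is called with $F$. If none of its side children has announced a pair, it passes $F$ to its side children. Otherwise, for every $\tau \in G$ whose voter has announced a pair $(\tau_0,\tau_1)$, it discards that voter, replaces $\tau$ in $G$ by $\tau_0$ and $\tau_1$, and creates voters at these two strings. It then calls only its main child, with the new $G$.

\bigskip
\noindent\emph{Voters.}
We number the voters in order of creation, and give voter $k$ the \emph{threshold} $\delta = 2^{-k-4}$. The \emph{weight} of a set $A$ of extensions of $\sigma$ is $w_s(A) = \mu_s(A)/\mu_s(\sigma)$; we omit $s$ if it is the current stage.

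Suppose that $\cyl{A}$ and $\cyl{B}$ are disjoint and $0 < x \leq \min(\delta,w(A),w(B))$. The voter can \emph{bet $x$ from $A$ to $B$}, with the following effect. If $Y(s) = 1$ the bet is \emph{won}, and the measure is multiplied by
\[1 - \frac{x}{w(A)} \text{ on } \cyl{A}, \qquad 1 + \frac{x}{w(B)} \text{ on } \cyl{B}.\]
If $Y(s) = 0$, the two signs are reversed. Where no bet applies, $\mu_{s+1}$ agrees with $\mu_s$.

A \emph{split} in $F$ is a pair of sets $A_0,A_1 \subseteq F$, each of weight at least $\delta$, such that $\Psi_e(\tau_0)$ and $\Psi_e(\tau_1)$ are incomparable for all $\tau_0 \in A_0$ and $\tau_1 \in A_1$. The voter stores a counter $n$, and sometimes a \emph{plan} $(A_0,A_1,B)$. It starts with $n=0$, no plan and no children. When called with $F$, it takes the following steps.

\begin{enumerate}[(V1)]
\item If it has a plan in which $A_0$ or $A_1$ has weight less than $\delta$, it drops that plan.
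\item If it has no plan and there is a split in $F$, it takes the first split $(A_0,A_1)$ and adopts the plan $(A_0,A_1,F \setminus (A_0 \cup A_1))$. In this case it also discards all its children and resets $n$ to $0$.
\item If it now has a plan, it ends the call with the first applicable action below.
\begin{enumerate}[(a)]
\item If $B \neq \emptyset$, it bets $\min(\delta,w(B))$ from $B$ to $A_1$.
\item If $w(A_0) \neq w(A_1)$, it bets $\min(\delta,\frac12|w(A_0) - w(A_1)|)$ from the heavier of these sets to the lighter.
\item If some $A_i$ has more than one member, it takes the first two members of the first such $A_i$, named $\tau,\tau'$ so that $w(\tau) \leq w(\tau')$, and bets $\min(\delta,w(\tau))$ from $\{\tau\}$ to $\{\tau'\}$.
\item Otherwise $A_0 = \{\tau_0\}$ and $A_1 = \{\tau_1\}$, both of weight $\frac12$, and it \emph{announces} the pair $(\tau_0,\tau_1)$.
\end{enumerate}
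\item If it has no plan, let $U = \{\tau \in F \mid |\Psi_e(\tau)| \geq n\}$.
\begin{enumerate}[(a)]
\item If $w(U) \geq 4\delta$, the call is an \emph{election}. The voter discards its side children and creates new ones, namely a guard with index $e+1$ at every member of $F$. If $n = 0$, it creates a second such family of guards, its main children. If $n > 0$, it passes $F$ to its main children. Finally, it increases $n$ by one.
\item If $w(U) < 4\delta$, the call is \emph{quiet}, and the voter passes $F$ to its side children.
\end{enumerate}
\end{enumerate}

A call which reaches (V4) with $n=0$ is always an election, so the children exist when they are needed. This completes the construction.

We say that a procedure \emph{receives} $F$ at stage $s$ if it is called with $F$, or if it is a guard created at stage $s$ and $F$ consists of just its root.

\begin{lem}\label{lem-local}
The construction defines a fair system, and voters betting at the same stage have incomparable roots. Furthermore, if a procedure $P$ with root $\sigma$ is called with $F$ at stage $s$, then:
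\begin{enumerate}[\rm (i)]
\item $F$ is a front above $\sigma$ which refines all fronts that $P$ received earlier;
\item $\mu_{s+1}(\sigma) = \mu_s(\sigma)$, and for each $\tau \in F$ the measure $\mu_{s+1}$ is a constant multiple of $\mu_s$ on $\cyl{\tau}$.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on the stages, and within a stage on the order of the calls. A front above a live string remains a front when its dead members are deleted. Consider the sets stored by $P$: the roots of a family of its children, or the union of its plan. Each of these is a front whose members come from fronts that $P$ has received. The received fronts are prefix-free and are refined by $F$, so $F$ also refines the stored ones. It follows that (i) passes from $P$ to the children it calls. It also follows that every string which $P$ or a descendant of $P$ uses in a bet at this stage is an initial segment of a member of $F$.

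A procedure which bets calls no children, and the children called by any one procedure have pairwise incomparable roots. So, the voters which bet have incomparable roots, and the only bets affecting $\cyl{\sigma}$ are placed by $P$ or its descendants. Each of these preserves the measure of the root of the voter placing it. Together with the previous paragraph, this gives (ii).

Each stage is finite, because a guard is not called at the stage of its creation. It uses only strings of length at most $s$, and hence only $Y \uh s$. Finally, the two outcomes of a bet average to $\mu_s$.
\end{proof}

Next, we show that procedures do not interfere with each other, and that some uncertainty about $Z$ is always handed down. Call a set of strings $F$ \emph{undisturbed} at stage $t$ if there is a $c \geq 0$ with $\mu_{t+1}(\tau) = c\mu_t(\tau)$ for all $\tau \in F$.

\begin{lem}\label{lem-protect}
Let $P$ receive $F$ at stage $s$. Let $s'$ be the next stage at which $P$ is called or discarded, or $s' = \infty$ if there is none.
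\begin{enumerate}[\rm (i)]
\item $F$ is undisturbed at every stage $t$ with $s < t < s'$.
\item If $P$ is called with $F'$ at stage $s'$, and $\tau' \in F'$ properly extends $\tau \in F$, then $\mu_{s'}(\tau') \leq \frac12\mu_{s'}(\tau)$.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on the number of ancestors of $P$. For the initial guard we have $s' = s+1$, so (i) is vacuous. All bets up to and including stage $s$ use strings of length at most $s$, so $\mu_{s+1}$ is a multiple of $\lambda$ on $\cyl{\tau}$, which gives (ii).

Now let $Q$ be the parent of $P$. Whenever $Q$ is called at a stage $r$, write $E_r$ for its front. Note that $Q$ is called at stage $s$.

For (i), first suppose that $Q$ is not called at stage $t$. By induction, its most recent front is undisturbed. Up to a $\mu_t$-null set, each cylinder of $F$ is a union of cylinders of that front, so $F$ is undisturbed as well. If $Q$ is called at stage $t$, then it neither calls nor discards $P$. This can happen in only two ways.
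\begin{enumerate}[(A)]
\item $P$ is a main child, and $Q$ calls its side children. The roots of these include all live members of $F$, since they are only replaced when the main children receive a front. By Lemma \ref{lem-local}, the members of $F$ keep their measure.
\item $P$ is a side child of a splitter $Q$, which calls its main child with a front containing the root of $P$. By Lemma \ref{lem-local}, the measure above this root is only multiplied by a constant.
\end{enumerate}
In both cases $F$ is undisturbed.

For (ii), first suppose that $P$ is the main child of a splitter. Then $\tau'$ belongs to a pair which the voter at $\tau$ announced during the last call of $Q$ before $s'$. At that stage $\tau'$ had half the measure of $\tau$, and no bet affected $\cyl{\tau}$. By (i) for $Q$, the ratio is still $\frac12$ at stage $s'$.

In all other cases $F \subseteq E_s$ and $F' \subseteq E_{s'}$. Let $r \in (s,s']$ be the first call of $Q$ with $\tau \notin E_r$, and take $\tau'' \in E_r$ with $\tau \subsetneq \tau'' \subseteq \tau'$. By (ii) for $Q$ we have $\mu_r(\tau'') \leq \frac12\mu_r(\tau)$. So, it is enough to show that no stage $t \in [r,s')$ changes the ratio between the measures of $\tau''$ and $\tau$.

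If $Q$ is not called at stage $t$, this follows from (i) for $Q$. In case (B) it is immediate. In case (A), $Q$ is a voter, and its side child at $\tau$ is a guard created at stage $s$. This guard first received a front other than $\{\tau\}$ at stage $r$, so it has a splitter at $\tau''$. Both the guard and this splitter are called at stage $t$, so $\tau$ and $\tau''$ keep their measure by Lemma \ref{lem-local}.
\end{proof}

\section{The outcome of the votes}\label{sec-votes}

We now study a single voter, with root $\sigma$, index $e$ and threshold $\delta$. First, let us check that it cannot keep gambling forever.

\begin{lem}\label{lem-finite}
If $Y$ is 2-random, then every voter bets only finitely often.
\end{lem}
\begin{proof}
Fix $k$, $t$ and $M$. Consider the class of those $Y$ for which voter $k$ bets infinitely often, but never wins $M$ consecutive bets after stage $t$. This is a $\Pi^0_2$-class, and it is null because the decision to bet at stage $s$ depends only on $Y \uh s$. So, if $Y$ is 2-random, a voter which bets infinitely often has arbitrarily long and arbitrarily late runs of wins.

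Towards a contradiction, consider such a voter and let $N = 1/\delta$. By Lemma \ref{lem-protect}(i), the weights in its plan change only through its own bets. A win never causes the plan to be dropped. At most $N$ consecutive wins complete (V3a), and at most $N$ more complete (V3b). Thus, at some point $B = \emptyset$ and $w(A_0) = w(A_1) = \frac12$. Bets in (V3c) preserve this, so the plan is never dropped afterwards. Each further run of $N$ wins kills a member of the finite set $A_0 \cup A_1$, a contradiction.
\end{proof}

The reason for keeping the bets small is the following lemma.

\begin{lem}\label{lem-slow}
Let the voter be called with $F$ at stage $s$, let $A \subseteq F$, and let $t > s$ be a stage by which the voter has not been discarded. Suppose that either it is not called strictly between $s$ and $t$, or that $s$ is an election and all calls strictly between $s$ and $t$ are quiet. Then $|w_t(A) - w_s(A)| \leq \delta$.
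\end{lem}
\begin{proof}
The bets affecting $\cyl{\sigma}$ at stage $s$ are placed by the voter or its descendants, whose thresholds are at most $\delta$. Such a bet, placed at a root $\sigma'$, changes the measure of any set by at most $\delta\mu_s(\sigma')$. These roots are incomparable extensions of $\sigma$, and $\mu_{s+1}(\sigma) = \mu_s(\sigma)$. Therefore $|w_{s+1}(A) - w_s(A)| \leq \delta$.

The later stages before $t$ do not change the weight of $A$. If the voter is not called, this follows from Lemma \ref{lem-protect}(i). At a quiet call it follows from Lemma \ref{lem-local}, because the roots of the side children are the live members of $F$.
\end{proof}

\begin{prop}\label{prop-elect}
At an election with front $F$ and counter $n$, there is a unique string $\rho$ of length $n$, the \emph{winner}, such that
\begin{align*}
w(\{\tau \in F \mid \rho \subseteq \Psi_e(\tau)\}) &> 3\delta,\\
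w(\{\tau \in F \mid \Psi_e(\tau) \text{ is incomparable with } \rho\}) &< \delta.
\end{align*}
If no plan is adopted between two consecutive elections, then the second winner extends the first.
\end{prop}
\begin{proof}
Since the voter reached (V4), there is no split in $F$. Divide $U$ into classes according to the value of $\Psi_e(\tau) \uh n$. If all classes had weight less than $\delta$, some union of classes would have weight in $[\delta,2\delta)$, and would form a split with the rest of $U$. So, the class of some $\rho$ has weight at least $\delta$. As there is no split, the second inequality holds for this $\rho$. The first inequality and uniqueness follow, since $w(U) \geq 4\delta$.

Now let $\rho'$ be the next winner, elected with front $F'$. By Lemma \ref{lem-slow}, the members $\tau$ of $F'$ with $\rho \subseteq \Psi_e(\tau)$ still have weight more than $2\delta$. Those with $\rho' \subseteq \Psi_e(\tau)$ have weight more than $3\delta$. There is no split in $F'$, so $\rho$ and $\rho'$ are comparable, and $|\rho'| = |\rho| + 1$.
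\end{proof}

Next, we collect the sets $Z$ about which a voter is mistaken. We do this in a $\Sigma^0_2$ way, without asking whether the voter is called infinitely often.

\begin{defi}
A call of a voter at stage $s$ is \emph{settled} if it reaches (V4), and afterwards the voter is never discarded and never adopts a plan. For two kinds of settled calls we define a subset $D_s$ of the front.
\begin{enumerate}[(1)]
\item If the call is an election, $D_s$ consists of those $\tau$ for which $\Psi_e(\tau)$ is incomparable with the winner.
\item If the call is quiet and no later call is an election, $D_s$ is the set $U$ from (V4).
\end{enumerate}
We let $\E_k$ be the class of pairs $(Y,Z)$ such that, in the construction along $Y$, voter $k$ has a call $s$ of one of these kinds with $Z \in \cyl{D_s}$.
\end{defi}

\begin{prop}\label{prop-error}
The classes $\E_k$ are uniformly $\Sigma^0_2$, and $\nu(\E_k) \leq 2^{-k}$.
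\end{prop}
\begin{proof}
What happens at stage $s$ is computable from $Y$, and the conditions on later stages are $\Pi^0_1$. This proves the first claim.

For the second, fix $Y$ such that $\mu^Y$ exists, and consider the calls of voter $k$ of one fixed kind. At each such call $t$ we have $w_t(D_t) < 4\delta$. If $s < t$ are two such calls, then every member of the front at stage $t$ which extends a member of $D_s$ is in $D_t$. For kind (1) this holds because the winners extend each other, and for kind (2) because the counter no longer changes. Thus, $\cyl{D_s} \setminus \cyl{D_t}$ is a clopen class which is null for $\mu_t$, and hence for $\mu^Y$.

If there are infinitely many calls of this kind, then taking the limit along them gives $\mu^Y(D_s) \leq 4\delta$ for every $s$. If there is a last one, say $t$, then Lemma \ref{lem-slow} applies at all later stages: for kind (1) all later calls are quiet, and for kind (2) there are no later calls. So, in this case $\mu^Y(D_t) \leq 5\delta$.

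Since the classes $\cyl{D_s}$ increase up to $\mu^Y$-null sets, in both cases their union has measure at most $5\delta$. The two kinds together contribute at most $10\delta \leq 2^{-k}$, and we conclude by Proposition \ref{prop-limit}.
\end{proof}

\section{Minimal covers and algorithmic randomness}\label{sec-covers}

Finally, we put the pieces together. Different sets $Z$ are looked after by different procedures, so the usual true path has to be replaced by one that depends on $Z$.

\begin{defi}
Let $Z$ survive. A procedure \emph{follows} $Z$ if its root is an initial segment of $Z$, it is called infinitely often, and its fronts contain arbitrarily long initial segments of $Z$.
\end{defi}

If $Z$ survives, then every front above an initial segment of $Z$ contains exactly one initial segment of $Z$. For a fixed procedure, the lengths of these segments do not decrease.

\begin{lem}\label{lem-follow}
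Let $Y$ be 2-random, let $Z$ survive, and let $P$ be a guard with index $e$ which follows $Z$. Then one of the splitters of $P$ follows $Z$, and either the main child or one of the voters of this splitter follows $Z$. In both cases, some guard with index $e+1$ which descends from this splitter follows $Z$.
\end{lem}
\begin{proof}
The guard $P$ is eventually called with a front other than its root. It then creates a splitter at an initial segment of $Z$, and this splitter follows $Z$. Its stored front $G$ always contains an initial segment of $Z$. If this segment is replaced infinitely often, then the main child follows $Z$ and we are done.

Otherwise, some $\tau \subseteq Z$ stays in $G$ forever, and the voter at $\tau$ never announces a pair. A splitter never calls its main child at two consecutive calls, so this voter follows $Z$. By Lemma \ref{lem-finite}, all its sufficiently late calls are settled. If it holds infinitely many elections, then one of its final main children follows $Z$. If not, then one of its final side children does.
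\end{proof}

The initial guard follows every surviving $Z$, so the lemma applies to each index in turn.

\begin{prop}\label{prop-atom}
For almost every $Y$, the measure $\mu^Y$ has no atoms.
\end{prop}
\begin{proof}
Let $Y$ be 2-random and such that $\mu^Y$ exists. If $Z$ does not survive, then clearly $\mu^Y(\{Z\}) = 0$. Otherwise, Lemma \ref{lem-follow} gives initial segments $\sigma_0 \subseteq \tau_0 \subseteq \sigma_1 \subseteq \tau_1 \subseteq \dots$ of $Z$, where $\sigma_e$ is the root of a guard following $Z$ and $\tau_e$ is the root of one of its splitters.

By Lemma \ref{lem-protect}(ii), we have $\mu_s(\tau_e) \leq \frac12\mu_s(\sigma_e)$ at the stage $s$ at which this splitter is created. The ratio never changes afterwards: use Lemma \ref{lem-local} at the stages at which the guard is called, and Lemma \ref{lem-protect}(i) at the others. Therefore $\mu^Y(\sigma_{e+1}) \leq \frac12\mu^Y(\sigma_e)$ for all $e$, and $\mu^Y(\{Z\}) = 0$.
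\end{proof}

\begin{thm}\label{thm-main}
There is a Turing functional $\Gamma$, total on the non-computable sets and preserving Lebesgue measure, such that for every 2-random $X$ the degree of $X$ is a minimal cover of the degree of $\Gamma(X)$. Furthermore, if $X$ is $n$-random with $n \geq 2$, then so is $\Gamma(X)$.
\end{thm}
\begin{proof}
Apply Proposition \ref{prop-transfer} to the fair system of section \ref{sec-construction}. Let $X$ be 2-random, $Y = \Gamma(X)$ and $Z = \Delta(X)$. Then $Y$ is 2-random, $Z$ survives and $X \equiv_T Y \oplus Z$. Only the claim about minimal covers remains to be proven.

For each $e$, the class of pairs $(Y',Z')$ with $\Phi_e(Y') = Z'$ is $\Pi^0_2$, and it is $\nu$-null by Propositions \ref{prop-limit} and \ref{prop-atom}. So $Z \not\leq_T Y$, and hence $Y <_T X$.

Now let $W$ be a set with $Y \leq_T W \leq_T Y \oplus Z$. By Propositions \ref{prop-transfer} and \ref{prop-error}, there are only finitely many $k$ with $(Y,Z) \in \E_k$. Choose $e$ with $\Phi_e(Y \oplus Z) = W$ such that none of these finitely many voters has index $e$. By Lemma \ref{lem-follow}, some splitter with index $e$ follows $Z$, and there are two cases.

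First, assume that its main child follows $Z$. We compute $Z$ from $Y \oplus W$, starting from the root of the splitter. Given an initial segment $\tau \in G$ of $Z$, use $Y$ to run the construction until $\tau$ is replaced by a pair $\tau_0,\tau_1$. This happens by assumption, and $Z$ extends one of the two strings because it survives. Since $\Psi_e(\tau_0)$ and $\Psi_e(\tau_1)$ are incomparable, this is the unique $\tau_i$ with $\Psi_e(\tau_i) \subseteq W$. Repeating this, we see that $W \equiv_T X$.

Otherwise, a voter with index $e$ follows $Z$; let $k$ be its number, so that $(Y,Z) \notin \E_k$. As in the proof of Lemma \ref{lem-follow}, all its calls from some stage $s_0$ on are settled. Suppose that it holds only finitely many elections, and let $n$ be the final value of its counter. Since $W$ is total and the voter follows $Z$, at every sufficiently late call its front contains some $\tau \subseteq Z$ with $|\Psi_e(\tau)| \geq n$. Such a call is of kind (2), so $(Y,Z) \in \E_k$, a contradiction.

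So, there are infinitely many elections after stage $s_0$. By Proposition \ref{prop-elect}, their winners are initial segments of a single set $V$, and $V \leq_T Y$. If $V \neq W$, then at every sufficiently late election the front contains some $\tau \subseteq Z$ for which $\Psi_e(\tau)$ is incomparable with the winner. This again gives $(Y,Z) \in \E_k$. Therefore $W = V$, and $W \equiv_T Y$.
\end{proof}

\begin{cor}
Almost every Turing degree is a minimal cover. For every $n \geq 2$, every $n$-random degree is a minimal cover of an $n$-random degree.
\end{cor}

The bound $n \geq 2$ is optimal: the degree $\mathbf{0}'$ contains a 1-random set, namely Chaitin's $\Omega$, but it is not a minimal cover \cite{jockusch-soare}. Let us also note that the degree being covered is far from unique.

\begin{cor}
Every 2-random degree is a minimal cover of infinitely many degrees.
\end{cor}
\begin{proof}
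Our proof relativises to any oracle $A$: if $X$ is 2-random relative to $A$, then the degree of $A \oplus X$ is a minimal cover of a degree which computes $A$. Now let $X$ be 2-random, let $m \geq 2$, and write $X = X_0 \oplus \dots \oplus X_{m-1}$. By van Lambalgen's theorem for 2-randomness (see \cite[section 6.9]{dh}), each $X_i$ is 2-random relative to $A_i = \bigoplus_{j \neq i} X_j$. So, the degree of $X$ is a minimal cover of a degree $\mathbf{y}_i$ which computes $A_i$. These $m$ degrees are distinct, because $A_i \oplus A_j$ computes $X$ for $i \neq j$.
\end{proof}

Theorem \ref{thm-main} realises the two-element lattice as an interval whose top is any given 2-random degree. We end by asking how far this can be extended.

\begin{question}
Which finite lattices occur, for almost every degree $\mathbf{x}$, as an interval $[\mathbf{y},\mathbf{x}]$ in the Turing degrees?
\end{question}

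\begin{thebibliography}{99}

\bibitem{bdl}
G.~Barmpalias, A.~R. Day and A.~E.~M. Lewis-Pye, \emph{The typical Turing degree}, Proc. London Math. Soc. \textbf{109} (2014), 1--39.

\bibitem{dh}
R.~G. Downey and D.~R. Hirschfeldt, \emph{Algorithmic randomness and complexity}, Springer, 2010.

\bibitem{jockusch-shore}
C.~G. Jockusch, Jr. and R.~A. Shore, \emph{Pseudo-jump operators II: transfinite iterations, hierarchies and minimal covers}, J. Symbolic Logic \textbf{49} (1984), 1205--1236.

\bibitem{jockusch-soare}
C.~G. Jockusch, Jr. and R.~I. Soare, \emph{Minimal covers and arithmetical sets}, Proc. Amer. Math. Soc. \textbf{25} (1970), 856--859.

\bibitem{kautz}
S.~M. Kautz, \emph{Degrees of random sets}, Ph.D. thesis, Cornell University, 1991.

\bibitem{kumabe}
M.~Kumabe, \emph{Every $n$-generic degree is a minimal cover of an $n$-generic degree}, J. Symbolic Logic \textbf{58} (1993), 219--231.

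\bibitem{kuyper}
R.~Kuyper, \emph{Levels of uniformity}, arXiv preprint, May 2015.

\bibitem{lmss}
K.~de~Leeuw, E.~F. Moore, C.~E. Shannon and N.~Shapiro, \emph{Computability by probabilistic machines}, Automata studies, Princeton University Press, 1956, 183--212.

\bibitem{lewis-pye}
A.~E.~M. Lewis-Pye, \emph{The search for natural definability in the Turing degrees}, Computability \textbf{7} (2018), 189--235.

\bibitem{paris}
J.~B. Paris, \emph{Measure and minimal degrees}, Ann. Math. Logic \textbf{11} (1977), 203--216.

\bibitem{sacks}
G.~E. Sacks, \emph{Degrees of unsolvability}, Princeton University Press, 1963.

\bibitem{spector}
C.~Spector, \emph{On degrees of recursive unsolvability}, Ann. of Math. \textbf{64} (1956), 581--592.

\bibitem{zl}
A.~K. Zvonkin and L.~A. Levin, \emph{The complexity of finite objects and the development of the concepts of information and randomness by means of the theory of algorithms}, Russian Math. Surveys \textbf{25} (1970), no.~6, 83--124.

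\end{thebibliography}

\end{document}
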